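\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}^d}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\tu}{\tilde u}
\newcommand{\tv}{\tilde v}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak\smallskip}

\title{Blow-up Rate and Collapse for the Fully Parabolic\\ Keller--Segel System with Critical Degenerate Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Unbounded solutions of the fully parabolic Keller--Segel system with the critical diffusion exponent $m=2-2/d$ are described in every dimension $d\ge3$, for arbitrary mass and without symmetry. Each of them blows up at a finite time $T$, and its maximal density is comparable to $(T-t)^{-d/2}$. The blow-up set is finite, and each of its points carries a Dirac mass strictly larger than the critical mass. The main point is that a concentrated, nearly steady aggregate cannot lose mass, which prevents it from shrinking ever more slowly.
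\end{abstract}

\noindent{\sc keywords}: Keller--Segel; degenerate diffusion; blow-up rate; chemotactic collapse; critical mass

\noindent Mathematics Subject Classification: 35B44, 35K65, 35K40, 35B33, 35Q92.

\section{Introduction}
This paper is concerned with the Cauchy problem
\begin{equation}\label{P}
\begin{cases}
\ \partial_t u=\Delta u^m-\nabla\cdot(u\nabla v), & x\in\R,\ t>0,\\
\varepsilon\partial_t v=\Delta v-\gamma v+u, & x\in\R,\ t>0,\\
u(x,0)=u_0\ge0,\quad v(x,0)=v_0\ge0, & x\in\R,
\end{cases}
\end{equation}
where $\varepsilon>0$, $\gamma\ge0$, and
\[
m=2-\frac2d,\qquad d\ge3 .
\]
The mass $M:=\int u\,dx>0$ is conserved, and the functional
\[
\cL(u,v):=\int_{\R}e(u,v)\,dx,\qquad e(u,v):=\frac{u^m}{m-1}-uv+\frac{|\nabla v|^2}2+\frac{\gamma v^2}2,
\]
is nonincreasing in time. On pairs of mass $M$ it is bounded from below exactly when $M\le M_*$, where
\begin{equation}\label{Mstar}
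M_*:=\Bigl(\frac{2}{(m-1)C_*^2}\Bigr)^{\frac d2},\qquad
C_*^2:=\sup_{u\ne0}\frac{\int u(-\Delta)^{-1}u\,dx}{\|u\|_{L^1}^{2/d}\|u\|_{L^m}^m}.
\end{equation}

We have three aims, all for solutions of arbitrary mass and without symmetry:
\begin{itemize}
\item[1.] to show that blow-up cannot take place in infinite time,
\item[2.] to determine the rate of every blow-up,
\item[3.] to identify the singularity that is formed.
\end{itemize}

We first review what is known. Problem \eqref{P} is the case of direct signal production in the family of systems studied by Mimura \cite{M24}. For indirect production, that paper constructs global solutions below the mass at which the Lyapunov functional ceases to be bounded from below, and leaves open what happens above it. For \eqref{P}, global existence for $M<M_*$ was obtained with minimizing movements by Blanchet--Lauren\c cot \cite{BL13}; see also Mimura \cite{M17}. Lauren\c cot--Mizoguchi \cite{LM} proved that radial solutions with negative energy blow up in finite time when $d=3,4$ and $\gamma>0$. The closest earlier work is that of Ishige--Lauren\c cot--Mizoguchi \cite{ILM}, who showed in a radial setting that blow-up is of type II, meaning that $(T-t)\|u(t)\|_{L^\infty}$ is unbounded. To our knowledge, no upper bound for the rate was available, even for radial solutions, and blow-up in infinite time had not been excluded.

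Related models behave differently. The parabolic-elliptic system $\varepsilon=\gamma=0$ has the same critical mass \cite{BCL}, and it has self-similar solutions blowing up at the rate $(T-t)^{-1}$ \cite{BL12,SV}. For $m=1$ and $d=2$, the blow-up solutions of Herrero--Vel\'azquez \cite{HV} concentrate exactly the critical mass.

Our results apply to the following class of solutions.

\begin{defn}[weak solutions]\label{def}
Let $u_0\in(L^1\cap L^\infty)(\R)$, $v_0\in(H^1\cap W^{1,\infty})(\R)$ and $0<T\le\infty$. A pair $(u,v)$ of non-negative functions is a \textbf{weak solution} on $[0,T)$ if, for every $T'<T$,
\begin{itemize}
\item[\rm(i)] $u\in L^\infty(0,T';L^1\cap L^\infty)$ and $u^m\in L^2(0,T';H^1)$,
\item[\rm(ii)] $v\in L^2(0,T';H^2)\cap H^1(0,T';L^2)$,
\item[\rm(iii)] \eqref{P}, including the initial conditions, holds in the sense of distributions.
\end{itemize}
It is \textbf{maximal} if $T=\infty$ or if $u$ is unbounded on $\R\times(0,T)$.
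\end{defn}

For smooth compactly supported data, maximal solutions are obtained by regularizing the diffusion; see \cite{IY,LM}. We need this only for the last assertion of Corollary \ref{cor}. Uniqueness is never used.

The first theorem meets aims 1 and 2. We write $A\asymp B$ when $A/B$ lies between two positive constants, which may depend on the solution.

\begin{thm}[universal blow-up rate]\label{rate}
Let $(u,v)$ be a weak solution on $[0,T)$, where $T\le\infty$, and assume that $u$ is unbounded. Then $T<\infty$, and for all $t$ close to $T$,
\[
\|u(t)\|_{L^\infty}\asymp(T-t)^{-\frac d2},\qquad
\|v(t)\|_{L^\infty}\asymp\|u(t)\|_{L^m}^m\asymp-\cL(u(t),v(t))\asymp(T-t)^{-\frac{d-2}2}.
\]
In particular, every time-global weak solution is uniformly bounded.
\end{thm}

The second theorem describes the singularity.

\begin{thm}[collapse]\label{collapse}
Under the assumptions of Theorem \ref{rate}, there is a nonempty finite set $\mathcal S=\{x_1,\dots,x_k\}$ such that $u$ is bounded up to time $T$ outside every neighborhood of $\mathcal S$. Moreover,
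\[
u(t)\rightharpoonup\sum_{i=1}^kM_i\delta_{x_i}+u_T\quad\text{narrowly as }t\uparrow T,
\]
where $0\le u_T\in L^1(\R)$ and $M_i>M_*$ for every $i$. In particular, $k<M/M_*$.
\end{thm}

It follows that the collapse masses are not quantized.

\begin{cor}[critical mass]\label{cor}
A maximal solution is time-global and bounded if $M\le M_*$, and it blows up in finite time if $\cL(u_0,v_0)<0$. The masses $M_i$ that occur in Theorem \ref{collapse} accumulate at $M_*$, although none of them equals $M_*$.
\end{cor}

Let us explain the mechanism. At a small length scale $\rho$, the cells relax in time $\rho^d$ and the signal in time $\rho^2$. If $\rho^2$ decreases slowly, the solution is locally close to a steady state of radius $\rho$, and we prove that
\[
\frac{d}{dt}\rho^2\approx-c\,(N-M_*),
\]
where $N$ is the mass of the aggregate. A barrier shows that $N$ is nondecreasing. Hence an aggregate that is slow now was slow at all earlier scales, and this leads to a contradiction. The main difficulty is that other aggregates may deform the one under study. Lemma \ref{tidal} bounds their tidal field by the dissipation, whatever their number, sizes and positions.

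That lemma is a quantitative form of the continuous Steiner symmetrization argument of Carrillo--Hittmeir--Volzone--Yao \cite{CHVY}. Modulation by orthogonality conditions is a standard device \cite{W}. The proof of Theorem \ref{collapse} adapts the nondegeneracy of blow-up of Giga--Kohn \cite{GK}, the doubling argument of \cite{PQS}, and the localized Lyapunov functional of Nagai--Senba--Suzuki \cite{NSS}.

Our theorems do not cover the three-component system of \cite{M24}. There the field of a distant aggregate is biharmonic, whereas Lemma \ref{tidal} uses that it is harmonic. We also do not prove convergence to a self-similar profile.

The paper is organized as follows. Section 2 derives uniform bounds at the natural scale of the solution. Section 3 treats steady states and lower bounds of $\cL$, and Section 4 proves a stability estimate for the steady state. From this, Section 5 obtains the equation for the scale. Section 6 proves Theorem \ref{rate}, and Section 7 proves Theorem \ref{collapse} and Corollary \ref{cor}.

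\section{Uniform bounds}
This section introduces the length scale of a solution and shows that the solution is uniformly regular at that scale. Passing to $(k^du,k^{d-2}v)(kx,k^dt)$ with $k^{d-2}=\varepsilon$ changes only $\varepsilon$ and $\gamma$, so we assume $\varepsilon=1$. Put
\[
\alpha:=d-2,\qquad p(u):=\frac m{m-1}u^{m-1},\qquad f(z):=\Bigl(\frac{m-1}mz_+\Bigr)^{\frac d\alpha},\qquad J:=\nabla u^m-u\nabla v .
\]
Thus $m-1=\alpha/d$ and $f(p(u))=u$. We denote by $G_\gamma$ the fundamental solution of $-\Delta+\gamma$ and set $G:=G_0$. Balls $B_r$ are centered at the origin, and $\|\cdot\|_q$ is the norm of $L^q(\R)$.

We use the chain rule of \cite[Lemma 1.5]{AL}. If $g(x,\xi)$ is monotone in $\xi$ and $g(\cdot,u)\in L^2(0,T';H^1)$, then
\begin{equation}\label{chain}
\frac d{dt}\int\!\!\int_0^{u}g(x,\xi)\,d\xi\,dx=-\int J\cdot\nabla\bigl(g(x,u)\bigr)\,dx .
\end{equation}
Let $\chi\equiv1$ or $\chi\in C_c^\infty(\R)$, and take $g=\chi^2(p(\max\{\xi,\sigma\})-p(\sigma))$. Adding the identities for $\int\chi^2uv$ and $\int\chi^2(|\nabla v|^2+\gamma v^2)$ and letting $\sigma\downarrow0$, we obtain
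\begin{equation}\label{energy}
\frac d{dt}\int\chi^2e(u,v)=-\int\chi^2\Bigl(\frac{|J|^2}u+|\partial_tv|^2\Bigr)-\int\bigl((p(u)-v)J+\partial_tv\nabla v\bigr)\cdot\nabla\chi^2 ,
\end{equation}
where $|J|^2/u=0$ on $\{u=0\}$. In particular,
\[
E(t):=\cL(u_0,v_0)-\cL(u(t),v(t))=\int_0^t\cD\,dt',\qquad \cD:=\int\Bigl(\frac{|J|^2}u+|\partial_tv|^2\Bigr)dx .
\]

\begin{defn}[scale and frames]
The \textbf{scale} of the solution is
\[
\lambda(t):=\Bigl(\sup_{0\le t'\le t}\|\nabla v(t')\|_\infty\Bigr)^{-\frac1{d-1}} .
\]
A \textbf{frame} is a pair $(\rho,a)\in(0,\infty)\times\R$. In this frame we write
\[
\tu(y,t):=\rho^du(a+\rho y,t),\qquad\tv(y,t):=\rho^\alpha v(a+\rho y,t),\qquad\tilde J:=\nabla\tu^m-\tu\nabla\tv .
\]
\end{defn}

By Duhamel's formula, $\lambda$ is positive and continuous on $(0,T)$. It is also nonincreasing.

\begin{prop}[uniform bounds]\label{bounds}
Assume that $u$ is unbounded. Then $\lambda(t)\to0$ as $t\uparrow T$. There are $\beta\in(0,1)$ and $C>0$ such that, for $t'\le t$ close to $T$ and in every frame with $\rho=\lambda(t)$,
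\begin{gather*}
\|\tu(t')\|_{C^\beta}+\|\tv(t')\|_{C^{2+\beta}}+\|\nabla\tv(t')\|_2+\rho^d\|\partial_tv(t')\|_\infty+\rho^\alpha E(t)\le C,\\
\rho^d\|\gamma v(t')\|_2^2\le C\gamma\rho^3,\qquad \|\tu(t)-\tu(t')\|_\infty\le C\bigl(\rho^{-d}(t-t')\bigr)^{\beta/2}.
\end{gather*}
The same holds for $A^{-1}\le\rho/\lambda(t)\le A$, with a constant $C_A$.
\end{prop}

We begin with a local estimate for the first equation.

\begin{lem}\label{local}
Suppose that $t_0\ge r^d$ and $|\nabla v|\le r^{1-d}$ in $B_r(x_0)\times(t_0-r^d,t_0)$. Then $r^du(x_0+ry,t_0+r^ds)$ is bounded and H\"older continuous on $B_{1/2}\times[-\frac14,0]$, with constants depending only on $d$ and $M$.
\end{lem}

\begin{proof}
By scaling, we may take $r=1$ and $(x_0,t_0)=(0,0)$. Test the equation with $\eta^2u^q$, where $q\ge m$ and $\eta$ is a cutoff function. Since $q+2-m\le q+m$, Young's inequality gives
\[
\sup_t\int\eta^2u^{q+1}+\iint|\nabla(\eta u^{\frac{q+m}2})|^2\le Cq^2\iint(\eta^2+|\nabla\eta|^2+|\eta\partial_t\eta|)(1+u)^{q+m}.
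\]
The Sobolev inequality then improves $q+1$ to $(1+\frac2d)(q+1)$. Let $Q_\varrho:=B_\varrho\times(-\varrho^2,0)$. Moser's iteration starting from $q=m$ yields, for $\frac34\le\varrho<\varrho'\le1$,
\[
\sup_{Q_\varrho}(1+u)^{m+1}\le\frac C{(\varrho'-\varrho)^{d+2}}\iint_{Q_{\varrho'}}(1+u)^{2m}\le\frac{C(1+M)}{(\varrho'-\varrho)^{d+2}}\sup_{Q_{\varrho'}}(1+u)^{2m-1}.
\]
Because $2m-1<m+1$, the usual absorption argument bounds $u$ in $Q_{3/4}$. Finally, bounded weak solutions of the porous medium equation with a bounded drift satisfy uniform interior H\"older estimates \cite[Theorem A]{HZ}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounds}]
Write $\lambda=\lambda(t)$. The function $u$ is bounded on an initial time interval, so Lemma \ref{local} gives $u\le C(1+\lambda^{-d})$ up to time $t$. Hence $\lambda\to0$, and the same lemma with $r=\lambda$ gives the bounds for $\tu$. Duhamel's formula yields
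\[
\|v\|_\infty\le\|v_0\|_\infty+C\int_0^\infty\min\{\lambda^{-d},s^{-\frac d2}\}\,ds\le C\lambda^{-\alpha}
\]
and, when $\gamma>0$,
\[
\|v\|_2\le\|v_0\|_2+C\int_0^\infty e^{-\gamma s}\min\{\lambda^{-\frac d2},s^{-\frac d4}\}\,ds\le C\lambda^{\frac{3-d}2}.
\]
Interior estimates for the heat equation on time intervals of length $\lambda^2$ now bound $\tv$ in $C^{2+\beta}$, after decreasing $\beta$. This also bounds $\partial_tv$. The remaining estimates follow from $\frac12\|\nabla v\|_2^2+E\le\cL(u_0,v_0)+M\|v\|_\infty$.
\end{proof}

\section{Steady states and lower bounds of $\cL$}
In this section we study pairs with small dissipation. By \eqref{Mstar}, for $u\ge0$,
\begin{equation}\label{HLS}
\cL(u,v)\ge\mathcal F(u):=\frac{\|u\|_m^m}{m-1}-\frac12\int u\,G_\gamma*u\ge\Bigl(1-\Bigl(\frac{\|u\|_1}{M_*}\Bigr)^{\frac2d}\Bigr)\frac{\|u\|_m^m}{m-1}.
\end{equation}
By \cite{BCL}, the supremum in \eqref{Mstar} is attained by a radial function $U$ with mass $M_*$ and support $\overline{B_1}$, which satisfies
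\[
U=f(V-\mu_*),\qquad V:=G*U,\qquad\mu_*:=V(1).
\]
We have $V'(r)<0$ for $r>0$, and $V=\mu_*r^{-\alpha}$ for $r\ge1$. Set $V_{\rho,a}(x):=\rho^{-\alpha}V((x-a)/\rho)$.

Let $\cK_K$ be the set of non-negative pairs $(u,v)$ such that $u^m\in H^1$, $v\in H^2$, $\|u\|_1\le M$ and
\[
\|u\|_{C^\beta}+\|v\|_{C^{2+\beta}}+\|\nabla v\|_2\le K .
\]
For such a pair, define
\[
\ee(u,v)^2:=\int\frac{|J|^2}u\,dx+\|\Delta v+u\|_2^2 .
\]
Suppose that $u$ is unbounded, $t$ is close to $T$ and $A^{-1}\le\rho/\lambda(t)\le A$. By Proposition \ref{bounds}, $(\tu,\tv)\in\cK_K$ at almost every such time, with $K=K(A)$. A change of variables gives
\begin{equation}\label{defect}
\int\frac{|\tilde J|^2}{\tu}\,dy\le\rho^{2d-2}\cD,\qquad \ee(\tu,\tv)^2\le2\rho^d\cD+C_A\gamma\rho^3 .
\end{equation}

\begin{prop}[compactness]\label{compact}
If $(u_n,v_n)\in\cK_K$ and $\ee(u_n,v_n)\to0$, then a subsequence of $v_n$ converges in $C^2_{\rm loc}$ to $0$ or to some $V_{\rho,a}$.
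\end{prop}

\begin{proof}
A subsequence converges in $C_{\rm loc}\times C^2_{\rm loc}$ to a pair $(u,v)$ with $\nabla u^m=u\nabla v$ and $-\Delta v=u$. Since $v\in L^{2d/\alpha}$, we have $v=G*u$. Suppose that $u\ne0$.

By \cite[Theorem 2.2]{CHVY}, every non-negative $u\in L^1\cap L^\infty$ with $u^m\in H^1_{\rm loc}$ and $\nabla u^m=u\nabla G*u$ is radially nonincreasing about some point. Hence $u=f(v-\mu)$ for a constant $\mu$. The radial solution $z=v-\mu$ of $-\Delta z=f(z)$ is determined by its value at the center, and scaling changes this value arbitrarily. Therefore $u$ is a translate of a rescaling of $U$.
\end{proof}

\begin{prop}[lower bound at small dissipation]\label{lower}
Let $\gamma\ge0$ and $(u_n,v_n)\in\cK_K$. If
\[
\int\frac{|J_n|^2}{u_n}\,dx+\|\Delta v_n-\gamma v_n+u_n\|_2^2\to0,
\]
then $\liminf_n\cL(u_n,v_n)\ge0$.
\end{prop}

\begin{proof}
As above, every locally uniform limit $u$ of translates of $u_n$ satisfies $\nabla u^m=u\nabla G_\gamma*u$. Multiply this by $x\chi(x/L)$ with a cutoff function $\chi$, symmetrize, and let $L\to\infty$. Since $|x|^\alpha G_\gamma(x)$ is radially nonincreasing, we obtain
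\[
d\int u^m=-\frac12\iint(x-y)\cdot\nabla G_\gamma(x-y)u(x)u(y)\ge\frac\alpha2\int u\,G_\gamma*u .
\]
This means that $\mathcal F(u)\ge0$.

Fix $\theta>0$. If $u_n(x)\ge\theta$, then $B_1(x)$ contains a mass of at least $c(\theta)>0$. After passing to a subsequence, we can therefore choose a maximal finite family of sequences $x_n^k$ with $u_n(x_n^k)\ge\theta$ and diverging mutual distances. We may assume that $u_n(x_n^k+\cdot)\to u^k$ locally uniformly.

By maximality, $u_n<\theta$ outside $\bigcup_kB_L(x_n^k)$ for large $L$ and $n$. The potential of this outer part is at most $C\theta^{\alpha/d}$. Consequently,
\[
\liminf_n\mathcal F(u_n)\ge\sum_k\mathcal F(u^k\one_{B_L})-C\theta^{\alpha/d}.
\]
Let $L\to\infty$ and then $\theta\to0$, and apply \eqref{HLS}.
\end{proof}

\section{Stability of the steady state}
The estimates of this section show that $\ee$ controls the local distance to the steady state, without any smallness assumption on the distant part of $u$. Define
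\[
Z:=\alpha V+y\cdot\nabla V,\qquad Z_0:=Z-\alpha\mu_*,\qquad Y_0:=-\Delta Z,\qquad Y_i:=\partial_iU\quad(1\le i\le d).
\]
Then $Z'(r)=-rU(r)$, $Z\ge0$, and $Z=0$ outside $B_1$. Each $Y_i$ has integral zero. With $f'_*:=f'(V-\mu_*)$ we have
\[
Y_0=dU+y\cdot\nabla U=f_*'Z_0,\qquad Y_i=f_*'\partial_iV .
\]
Since $f(V)=c|y|^{-d}$ for $|y|\ge1$, we can fix $R\ge20\sqrt d$ such that
\begin{equation}\label{R}
\int f(V-V(R))\,dy>M .
\end{equation}
We also fix a radial $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$.

\begin{prop}[stability]\label{stability}
For every $K$ there are $\theta,C>0$ with the following property. If $(u,v)\in\cK_K$ and
\begin{equation}\label{adapted}
\|v-V\|_{C^2(B_{3R})}\le\theta,\qquad\int(v-V)Y_i\,dy=0\quad(0\le i\le d),
\end{equation}
then, with $\ee=\ee(u,v)$,
\begin{gather}
\|\nabla(v-V)\|_{L^2(B_2)}^2+\|u-U\|_{L^2(B_3)}^2+\int_{B_{3R}\setminus B_2}u\le C\ee^2,\label{stab1}\\
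\Bigl|\int(\Delta v+u)Z+\int\chi\,y\cdot J-\alpha\mu_*\Bigl(\int\chi u-M_*\Bigr)\Bigr|\le C\ee^2.\label{stab2}
\end{gather}
\end{prop}

The left-hand sides are bounded on $\cK_K$, so we may assume that $\ee\le\theta$. Then $u-U$ is small in $L^2(B_{3R})$, and hence uniformly small there. Let $\mu$ be the mean of $v-p(u)$ over $B_{1/2}$, and define on $B_{3R}$
\[
z:=v-\mu,\qquad\bar u:=f(z),\qquad\psi:=p(u)-z,\qquad\varphi:=z-(V-\mu_*).
\]
Then $\varphi$ is uniformly small, and $z\le-c$ for $|y|\ge\frac32$. We split the proof into three lemmas. The first compares $u$ with $\bar u$ by means of
\[
h:=\int_{\bar u}^u(p(\xi)-z)\,d\xi=\frac{u^m}{m-1}-uz+\bar u^m .
\]

\begin{lem}\label{relative}
We have $\int_{B_{3R}}\bigl(h+(u-\bar u)^2\bigr)+\int_{B_{3R}\setminus B_2}u\le C\ee^2$.
\end{lem}

\begin{proof}
We first claim that
\begin{equation}\label{hlower}
(u-\bar u)^2+uz_-+u\psi^2\le Ch .
\end{equation}
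For the first term, use that $p'\ge c$ on bounded intervals. The second term is bounded by the formula for $h$. For the third, note that by the concavity of $p$ we have $|p(\xi)-p(u)|\le|\psi|/2$ whenever $|\xi-u|\le c|\psi|u$. So $|p(\xi)-z|\ge|\psi|/2$ on an interval of length $c|\psi|u$ between $u$ and $\bar u$.

Now introduce
\[
Q:=\int_{\bar u^m}^{u^m}\bigl(p(\xi^{1/m})-z\bigr)\,d\xi\ge0 .
\]
This is a $C^1$ function of $(u^m,z)$, and
\[
\nabla Q=\psi\nabla u^m-(u^m-\bar u^m)\nabla v=\psi J+h\nabla v .
\]
On $B_{1/2}$ we have $u\ge c$, $\nabla\psi=J/u$ and $h+Q\le C\psi^2$. Poincar\'e's inequality therefore gives $\int_{B_{1/2}}(h+Q)\le C\ee^2$.

For $\frac14\le|y|\le3R$ we have $\partial_rv\le-c$, so that $ch\le|\psi||J|-\partial_rQ$. Multiply this by a radial cutoff which vanishes for $r\le\frac14$ and equals $1$ for $r\ge\frac12$, and integrate along rays up to $r=3R$. The boundary term has a favorable sign. By \eqref{hlower},
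\[
\int_{B_{3R}}h\le C\ee^2+C\int_{B_{3R}}|\psi||J|\le C\ee^2+C\ee\Bigl(\int_{B_{3R}}h\Bigr)^{1/2}.
\]
The lemma follows from this and \eqref{hlower}.
\end{proof}

\begin{lem}[tidal estimate]\label{tidal}
The function $v_e:=G*(u\one_{\R\setminus B_{2R}})$ satisfies $|D^2v_e|\le C\ee$ in $B_2$.
\end{lem}

\begin{proof}
Since $v_e$ is harmonic in $B_2$, it suffices to bound its second derivative in every direction from above. We estimate $\partial_1^2v_e(x)$ for $x\in B_2$, in three steps.

\step{Step 1: balance of forces between segments}
For a level $k>0$ and almost every line parallel to the first axis, the part of $\{u>k\}$ on that line is a disjoint union of bounded open segments $I$. Summing over these segments and integrating over lines and levels defines a measure $\nu$ such that
\[
\int gu\,dy=\int\Bigl(\int_Ig\,dy_1\Bigr)d\nu(I).
\]
Let $c_I$ be the first coordinate of the midpoint of $I$. Put $\sigma(I):=\operatorname{sign}c_I$ if $|c_I|>1$, and $\sigma(I):=0$ otherwise. The function
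\[
\Phi(I,I'):=-\int_I\int_{I'}\partial_1G(y-y')\,dy_1'\,dy_1
\]
is antisymmetric. It has the sign of $c_I-c_{I'}$, because $-\partial_1G$ is odd in $y_1$ and positive for $y_1>0$, while the convolution of the indicators of two intervals is symmetric and decreasing about its center.

Since $u$ has the same value at both ends of $I$, we have $\int_I\partial_1p(u)\,dy_1=0$. Therefore
\begin{equation}\label{steiner}
\begin{split}
\frac12\iint(\sigma(I)-\sigma(I'))\Phi(I,I')\,d\nu\,d\nu
&=\int\sigma(I)\int_I\partial_1\bigl(p(u)-G*u\bigr)\,dy_1\,d\nu\\
&\le\|J\|_1+\|u\nabla G*(\Delta v+u)\|_1\le C\ee .
\end{split}
\end{equation}
The last step uses $\|\nabla G*g\|_{2d/\alpha}\le C\|g\|_2$. The integrand on the left is non-negative.

\step{Step 2: segments with a positive contribution}
The kernel $\partial_1^2G(x-y)$ is positive only in the cone $\Gamma:=\{y:d(y_1-x_1)^2>|y-x|^2\}$. On $\Gamma\setminus B_R$ we have $|y_1|\ge|y|/(2\sqrt d)\ge10$.

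For a segment $I$ disjoint from $B_R$, put $g(I):=\int_I\partial_1^2G(x-y)\,dy_1$. If $x_1$ lies in the closure of the range of $y_1$ on $I$, then integration in $y_1$ shows that $g(I)\le0$. The same inequality holds if $I\cap\Gamma=\emptyset$. Let $\mathcal I$ be the family of the remaining segments disjoint from $B_R$.

Consider $I\in\mathcal I$ on which $y_1>x_1$; the other case is symmetric. Then $y_1>-2$ on $I$, and $I$ contains a point with $y_1\ge10$. Hence $\sigma(I)=1$. For $y'\in B_1$, the negative part of $\int_I(y_1-y_1')|y-y'|^{-d}dy_1$ is cancelled by its reflection about $y_1'$, which lies in $I\cap\{y_1<4\}$. Consequently, for every segment $I'\subset B_1$,
\[
(\sigma(I)-\sigma(I'))\Phi(I,I')\ge c|I'|\int_{I\cap\Gamma}|y|^{1-d}\,dy_1\ge c|I'|\,g(I)_+ .
\]
Because $u$ is uniformly close to $U$,
\[
\int_{\{I'\subset B_1\}}|I'|\,d\nu\ge\int_{B_1}\Bigl(u-\max_{\partial B_1}u\Bigr)_+\ge c .
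\]
Thus \eqref{steiner} gives $\int_{\mathcal I}g(I)_+\,d\nu\le C\ee$.

\step{Step 3: conclusion}
We have $\partial_1^2v_e(x)=\int\int_{I\setminus B_{2R}}\partial_1^2G(x-y)\,dy_1\,d\nu(I)$. A segment meeting both $B_R$ and $\R\setminus B_{2R}$ has length at least $R$ inside $B_{2R}\setminus B_R$. By Lemma \ref{relative}, such segments have total $\nu$-measure at most $C\ee^2$, and each of them contributes at most $C$.

For the segments disjoint from $B_R$, replacing the inner integral by $g(I)$ causes a total error of at most $C\int_{B_{2R}\setminus B_R}u\le C\ee^2$. Step 2 now yields $\partial_1^2v_e(x)\le C\ee$.
\end{proof}

\begin{lem}[nondegeneracy]\label{nondeg}
If $\phi\in H^1(B_2)$ satisfies $\int\phi Y_i=0$ for $0\le i\le d$, then for every $\xi\in\R$,
\[
\|\phi\|_{H^1(B_2)}\le C\|\nabla\phi-\nabla G*(f_*'\phi)-\xi\|_{L^2(B_2)} .
\]
\end{lem}

\begin{proof}
By compactness, it suffices to show that $\phi=0$ when the right-hand side vanishes. In that case $\phi=G*(f_*'\phi)+\xi\cdot y+\text{const}$. This formula extends $\phi$ to a solution of $-\Delta\phi=f_*'\phi$ in $\R$.

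Expand $\phi$ in spherical harmonics. In each degree, the radial coefficients that are regular at the origin form a one-dimensional space. It is spanned by $Z_0$ in degree $0$, and by $\omega:=-V'>0$ in degree $1$.

A coefficient $\phi_n$ of degree $n\ge2$ is a multiple of $r^{-n-\alpha}$ for $r\ge1$, and
\[
\bigl(r^{d-1}(\phi_n'\omega-\phi_n\omega')\bigr)'=\bigl(n(n+\alpha)-(d-1)\bigr)r^{d-3}\phi_n\omega .
\]
If $\phi_n\not\equiv0$, we may assume that $\phi_n>0$ from $0$ up to its first zero $r_1\le\infty$. Integrating over $(0,r_1)$ gives a positive number on the right and a non-positive one on the left. Hence $\phi_n=0$.

Thus $\phi$ is a combination of $Z_0$ and the $\partial_jV$. The matrix of their products with the $Y_i$ is diagonal, with entries $\|\nabla Z\|_2^2>0$ and $\int f_*'(\partial_iV)^2>0$. Therefore $\phi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stability}]
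We treat the two estimates in turn.

\step{(i) proof of \eqref{stab1}}
In $B_2$ we have
\[
\nabla\varphi=\nabla G*\bigl((u-U)\one_{B_2}+u\one_{B_{2R}\setminus B_2}\bigr)+\nabla v_e-\nabla G*(\Delta v+u).
\]
Moreover, $\bar u-U=f_*'\varphi+o(1)\varphi$ uniformly as $\theta\to0$. Lemmas \ref{relative} and \ref{tidal} give
\[
\|\nabla\varphi-\nabla G*(f_*'\varphi)-\nabla v_e(0)\|_{L^2(B_2)}\le C\ee+o(1)\|\varphi\|_{L^2(B_2)}.
\]
Since $\int\varphi Y_i=0$, Lemma \ref{nondeg} yields $\|\varphi\|_{H^1(B_2)}\le C\ee$ for small $\theta$. Together with Lemma \ref{relative}, this proves \eqref{stab1}.

\step{(ii) proof of \eqref{stab2}}
The Taylor remainder of $f$ satisfies
\[
|\bar u-U-f_*'\varphi|\le C\bigl(1+|V-\mu_*|^{\frac d\alpha-2}\bigr)\varphi^2 .
\]
The weight is integrable in $r$, because $d/\alpha>1$ and $V'(1)\ne0$. By the trace inequality on spheres, the integral of the remainder over $B_2$ is $O(\ee^2)$. As $\int f_*'\varphi Z_0=\int\varphi Y_0=0$, we obtain $\int\chi(\bar u-U)Z_0=O(\ee^2)$. Hence
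\begin{equation}\label{first}
\int(\Delta v+u)Z=\int(u-U)Z=\alpha\mu_*\Bigl(\int\chi u-M_*\Bigr)+\int\chi(u-\bar u)Z_0+O(\ee^2).
\end{equation}

On the other hand,
\[
-\int\chi\,y\cdot J=\int(d\chi+y\cdot\nabla\chi)u^m+\int\chi u\,y\cdot\nabla v .
\]
The right-hand side vanishes when $u$ is replaced by $\bar u$, since $\nabla\bar u^m=\bar u\nabla v$. Subtract that identity and use $d(u^m-\bar u^m)=\alpha h+\alpha z(u-\bar u)$. By Lemma \ref{relative},
\[
-\int\chi\,y\cdot J=\int\chi(u-\bar u)(Z_0+\alpha\varphi+y\cdot\nabla\varphi)+O(\ee^2)=\int\chi(u-\bar u)Z_0+O(\ee^2).
\]
Combining this with \eqref{first} proves \eqref{stab2}.
\end{proof}

\section{Evolution of the scale}
From now on, until the proof of Corollary \ref{cor}, $u$ is unbounded. In this section we follow a single aggregate while little energy has been dissipated at the current scale.

Fix a small $\theta_0>0$ with the following properties. Whenever $\|v-V\|_{C^2(B_{3R})}\le\theta_0$, we have $\|\nabla v\|_\infty\ge\frac12\|\nabla V\|_\infty$, and the linear map
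\begin{equation}\label{matrix}
\mathbb R\times\R\ni(b,\omega)\mapsto\Bigl(\int\bigl(\alpha bv+(by+\omega)\cdot\nabla v\bigr)Y_i\Bigr)_{0\le i\le d}
\end{equation}
has a uniformly bounded inverse. Furthermore, $V$ is the only $V_{\rho,a}$ that satisfies \eqref{adapted} with $\theta=\theta_0$. Such a choice is possible because, at $v=V$, the map \eqref{matrix} is the diagonal matrix from the proof of Lemma \ref{nondeg}.

\begin{defn}[quiet times and adapted frames]
A time $t$ is \textbf{$\eta$-quiet} if $\lambda(t)\le\eta$ and $\lambda(t)^\alpha E(t)\le\eta$. A frame is \textbf{adapted} at time $t$ if $\tv(t)$ satisfies \eqref{adapted} with $\theta=\theta_0$.
\end{defn}

Every adapted frame satisfies $\rho\ge c_0\lambda(t)$, with a constant $c_0=c_0(d)\le1$.

\begin{prop}[equation for the scale]\label{ode}
There is $C_0=C_0(d)\ge1$ such that, for every $A>C_0$, the following hold with suitable $\eta_A,C_A>0$.
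\begin{itemize}
\item[\rm(i)] If $t$ is $\eta_A$-quiet and $\|\nabla v(t)\|_\infty=\lambda(t)^{1-d}$, there is an adapted frame at $t$ with $\rho\le C_0\lambda(t)$.
\item[\rm(ii)] Such a frame extends, forward and backward in time, to a $C^1$ curve of adapted frames, for as long as the time is $\eta_A$-quiet and $\rho\le A\lambda$.
\item[\rm(iii)] Along this curve there are a nondecreasing function $\delta$, an absolutely continuous function $\vartheta$ with $\rho^2/2\le\vartheta\le2\rho^2$, and functions $\kappa_1,\kappa_2$ with values in $[C_0^{-1},C_0]$, such that
\begin{equation}\label{ODE}
|\vartheta'+\kappa_1\delta-\kappa_2\gamma\rho^2|\le C_A\rho^d\cD\quad\text{a.e.}
\end{equation}
\end{itemize}
\end{prop}

We first show that adapted frames at quiet times are much closer to $V$ than the definition requires.

\begin{lem}\label{close}
Let $t_n$ be $\eta_n$-quiet, where $\eta_n\to0$, and let $(\rho_n,a_n)$ be frames with $c_0\le\rho_n/\lambda(t_n)\le A$. Then a subsequence of $\tv(t_n)$ converges in $C^2_{\rm loc}$ to $0$ or to some $V_{\rho,a}$. If the frames are adapted, the limit is $V$, and $\tu(t_n)\to0$ uniformly on $B_{3R}\setminus B_R$.
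\end{lem}

\begin{proof}
By the mean value inequality, there are times
\[
t_n'\in[t_n-\sqrt{\eta_n}\rho_n^2,t_n],\qquad t_n''\in[t_n-\sqrt{\eta_n}\rho_n^d,t_n]
\]
at which $\rho_n^d\cD(t_n')$ and $\rho_n^{2d-2}\cD(t_n'')$ are at most $A^\alpha\sqrt{\eta_n}$. By \eqref{defect}, Proposition \ref{compact} applies to $\tv(t_n')$. By Proposition \ref{bounds}, $\tv(t_n)$ and $\tv(t_n'')$ have the same limit. For adapted frames this limit is $V$, by the choice of $\theta_0$.

Along a subsequence, $\tu(t_n)$ and $\tu(t_n'')$ have a common locally uniform limit $\hat u$. By \eqref{defect}, $\nabla\hat u^m=\hat u\nabla V$. Suppose that $\hat u(y_0)>0$ for some $|y_0|\ge R$. On the component of $\{\hat u>0\}$ containing $y_0$ we have $p(\hat u)=V-\mu$, with a constant $\mu<V(R)$. This component is open and closed in the connected set $\{V>\mu\}$, so it equals that set. Then $\int\hat u\ge\int f(V-V(R))>M$ by \eqref{R}, which is impossible.
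\end{proof}

\begin{proof}[Proof of Proposition \ref{ode}]
There are four steps.

\step{Step 1: construction of the curve}
For (i), apply Lemma \ref{close} with $\rho_n=\lambda(t_n)$ and with $a_n$ chosen so that $|\nabla\tv(0,t_n)|\ge\frac12$. The limit is some $V_{\rho,a}$ with $\rho^{d-1}\le2\|\nabla V\|_\infty$. The implicit function theorem then provides an adapted frame for large $n$.

By Lemma \ref{close}, if $\eta_A$ is small, then
\begin{equation}\label{small}
\rho+\|\tv-V\|_{C^2(B_{3R})}+\sup_{B_{3R}\setminus B_R}\tu\quad\text{is as small as we wish}
\end{equation}
in every adapted frame with $\rho\le A\lambda$ at an $\eta_A$-quiet time. The implicit function theorem therefore continues the frame locally in time.

Introduce the time $s$ by $ds=\rho^{-2}dt$, and put
\[
b:=\rho\rho',\qquad\omega:=\rho a',\qquad X:=by+\omega,\qquad\mathcal R:=\Delta\tv+\tu-\gamma\rho^2\tv=\rho^d(\partial_tv)(a+\rho y).
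\]
In the moving frame, \eqref{P} becomes
\begin{equation}\label{moving}
\partial_s\tv=\mathcal R+\alpha b\tv+X\cdot\nabla\tv,\qquad\rho^\alpha\partial_s\tu=\nabla\cdot(\tilde J+\rho^\alpha\tu X).
\end{equation}
Differentiating the orthogonality conditions and inverting \eqref{matrix}, we find
\begin{equation}\label{speed}
|b|+|\omega|\le C\|\mathcal R\|_{L^2(B_1)}\le C_A\min\{1,(\rho^d\cD)^{1/2}\}.
\end{equation}
Thus the curve has bounded speed on compact time intervals, and (ii) follows.

\step{Step 2: a barrier}
The second equation in \eqref{moving} reads $\rho^\alpha\partial_s\tu=\nabla\cdot(\nabla\tu^m-\tu B)$, where $B:=\nabla\tv-\rho^\alpha X$. Choose $\kappa>0$ such that $V'\le-3\kappa$ on $[R,2R]$. By \eqref{small} and \eqref{speed}, on the annulus $R\le|y|\le2R$ we have $B\cdot y/|y|\le-2\kappa$, and $\nabla\cdot B$ is small.

Let $P:=\kappa(2R-|y|)_+$ and $w:=f(P)$. Since $\Delta P\le0$ and $f(P)=(m-1)Pf'(P)$, on this annulus we have
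\begin{equation}\label{barrier}
\nabla\cdot(\nabla w^m-wB)\le f'(P)\bigl(-\kappa^2+(m-1)P|\nabla\cdot B|\bigr)\le0 .
\end{equation}

\step{Step 3: the mass of the aggregate is nondecreasing}
Define
\[
N:=\int_{B_R}\tu+\int_{B_{2R}\setminus B_R}\min\{\tu,w\},\qquad\delta:=N-M_* .
\]
For small $\sigma>0$, let $g(y,\xi):=1$ in $B_R$, and $g(y,\xi):=\min\{1,(w^m-\xi^m)_+/\sigma\}$ elsewhere. By \eqref{small}, $\Xi:=g(y,\tu)$ equals $1$ on $B_{R+1}$. It vanishes outside $B_{2R}$ and is an admissible test function.

Write $q:=w^m-\tu^m$. The chain rule \eqref{chain}, applied in the moving frame, gives
\[
\rho^\alpha\frac d{ds}\int\!\!\int_0^{\tu}g\,d\xi\,dy=-\int(\nabla w^m-wB)\cdot\nabla\Xi+\int\bigl(\nabla q-(w-\tu)B\bigr)\cdot\nabla\Xi .
\]
The first term equals $-\int_{B_{2R}\setminus B_R}(1-\Xi)\nabla\cdot(\nabla w^m-wB)$, which is non-negative by \eqref{barrier}. In the second term, $\nabla\Xi=\sigma^{-1}\one_{\{0<q<\sigma\}}\nabla q$, and $|w-\tu|\le\sigma^{1/m}$ on $\{0<q<\sigma\}$. By Young's inequality this term is at least $-C\sigma^{\frac2m-1}$. Since $m<2$, letting $\sigma\downarrow0$ shows that $N$ is nondecreasing.

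\step{Step 4: the differential equation}
In this step, $\mathcal O$ denotes a quantity bounded by $C_A(\rho^d\cD+\gamma\rho^3)$. By \eqref{small}, Proposition \ref{stability} applies to $(\tu,\tv)$ at almost every time, and $\ee^2=\mathcal O$ by \eqref{defect}. In particular, $\int\chi\tu=N+\mathcal O$.

Let $\zeta$ be the compactly supported radial function with $\nabla\zeta=\chi y$, and put
\[
\Pi:=\int(\tv-V)Z,\qquad W:=\int\zeta\tu+\Bigl(\int|y|^2U\Bigr)\log\rho .
\]
Using \eqref{moving}, \eqref{speed}, \eqref{stab1} and the radial symmetry of $U$, $V$ and $Z$, we obtain
\[
\partial_s\Pi=\int\mathcal RZ+b\bigl(\|Z\|_2^2+\alpha\Pi\bigr)+\mathcal O,\qquad
\rho^\alpha\partial_sW=-\int\chi\,y\cdot\tilde J+\mathcal O .
\]
Set $\Theta:=\rho^{-\alpha}(\|Z\|_2^2/\alpha+\Pi)-W$. Since $\partial_s\rho=b\rho$, these identities and \eqref{stab2} give
\[
\rho^d\Theta'=\rho^\alpha\partial_s\Theta=\int\mathcal RZ+\int\chi\,y\cdot\tilde J+\mathcal O=\alpha\mu_*\delta-\gamma\rho^2\int\tv Z+\mathcal O .
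\]
Finally, define $\vartheta:=(\alpha\Theta/\|Z\|_2^2)^{-2/\alpha}$, so that $\vartheta'=-2\|Z\|_2^{-2}\vartheta^{d/2}\Theta'$. By \eqref{small}, $\vartheta/\rho^2$ is close to $1$ and $\int\tv Z$ is close to $\int VZ>0$. The error $C_A\gamma\rho^3$ is absorbed into $\kappa_2\gamma\rho^2$. This proves \eqref{ODE}, with bounds for $\kappa_1$ and $\kappa_2$ that depend only on $d$.
\end{proof}

\section{Proof of Theorem \ref{rate}}
For large $i$, let $t_i$ be the first time at which $\lambda=\lambda_i:=2^{-i}$. Then $t_i\uparrow T$ and $\|\nabla v(t_i)\|_\infty=\lambda_i^{1-d}$. Define the normalized duration of the $i$-th step by
\[
L_i:=\frac{t_{i+1}-t_i}{\lambda_i^2}.
\]

\begin{prop}\label{duration}
The numbers $L_i$ are bounded above and below by positive constants.
\end{prop}

We first show that long steps are quiet.

\begin{lem}\label{quiet}
For every $\eta'>0$ there are $i'$ and $L'$ such that, if $i\ge i'$ and $L_i\ge L'$, then $\lambda_i^\alpha E(t_i+\frac12L_i\lambda_i^2)\le\eta'$.
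\end{lem}

\begin{proof}
Consider a sequence of indices $i\to\infty$ with $L_i\to\infty$. Since $E(t_{i+1})\le C\lambda_i^{-\alpha}$, the second half of $[t_i,t_{i+1}]$ contains a time $\tau_i$ with $\lambda_i^d\cD(\tau_i)\le C/L_i$. By \eqref{defect}, Proposition \ref{lower} with $\gamma=0$ applies in the frame $(\lambda_i,0)$. The term $\gamma v^2/2$ in $\cL$ is non-negative, so $\liminf\lambda_i^\alpha\cL(u(\tau_i),v(\tau_i))\ge0$. Hence $\lambda_i^\alpha E(\tau_i)\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{duration}]
Duhamel's formula gives $\lambda_{i+1}^{1-d}\le\lambda_i^{1-d}+C(t_{i+1}-t_i)^{1/2}\lambda_i^{-d}$, which is the lower bound. Suppose that the $L_i$ are unbounded. We reach a contradiction in three steps.

\step{Step 1: choice of constants}
With $c_0$ and $C_0$ from Section 5, put
\[
C_1:=9C_0^4,\qquad C_2:=2C_0^2C_1,\qquad A:=5\sqrt{C_2},\qquad c_1:=\frac{c_0^2}{16C_2}.
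\]
Choose $n\in\mathbb N$ with $4^{-n}\le c_1$, and $\eta\le\eta_A$ with $2C_AA^d\eta\le c_0^2/4$. Let $i'$ and $L'$ be given by Lemma \ref{quiet} for $\eta':=2^{-(n+1)\alpha}\eta$, and increase $i'$ so that $\lambda_{i'}\le\eta$. Since the $L_i$ are unbounded, there is $j>i'+n$ with
\begin{equation}\label{record}
L_j=\max_{i'\le l\le j}L_l,\qquad c_1L_j>\max\{L',L_{i'},\dots,L_{i'+n}\}.
\end{equation}
By Lemma \ref{quiet}, all times in $[t_j,t_j+\frac12L_j\lambda_j^2]$ are $\eta$-quiet. Take an adapted frame at $t_j$ with $\rho\le C_0\lambda_j$, and extend it as far as Proposition \ref{ode} allows.

\step{Step 2: the excess mass is small}
We claim that
\begin{equation}\label{excess}
\delta(t_j)\le C_1\bigl(L_j^{-1}+\gamma\lambda_j^2\bigr).
\end{equation}
Otherwise the opposite inequality persists at later times, because $\delta$ is nondecreasing. Let $t\in[t_j,t_j+\frac12L_j\lambda_j^2]$. As long as $\rho\le3C_0\lambda_j$, which implies $\rho<A\lambda$, inequality \eqref{ODE} gives $\vartheta'\le-9C_0^3/L_j+C_A\rho^d\cD$. The integral of the last term is at most $C_AA^d\eta\lambda_j^2\le\lambda_j^2$. Therefore
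\[
\frac{\rho(t)^2}2\le\vartheta(t)\le3C_0^2\lambda_j^2-\frac{9C_0^3(t-t_j)}{L_j}.
\]
In particular, $\rho<3C_0\lambda_j$, so the curve exists on the whole interval. At its end the right-hand side is negative. This contradiction proves \eqref{excess}.

\step{Step 3: backward induction}
By monotonicity, the bound \eqref{excess} holds for $\delta(t)$ at all earlier times on the curve. Wherever $\vartheta\ge C_2\lambda_j^2$, the terms containing $\gamma$ in \eqref{ODE} and \eqref{excess} have a favorable sum, and $-\vartheta'\le C_2/L_j+C_A\rho^d\cD$. Since $\vartheta(t_j)\le C_2\lambda_j^2$, it follows that for $t\le t_j$ on the curve,
\begin{equation}\label{back}
\vartheta(t)\le C_2\lambda_j^2+\frac{C_2(t_j-t)}{L_j}+C_A\int_t^{t_j}\rho^d\cD\,dt' .
\end{equation}

We prove the following statement by downward induction on $i\in[i',j]$: the curve exists on $[t_i,t_j]$, and $\lambda_l^\alpha E(t_l)\le2^{-\alpha}\eta$ for $i\le l\le j$. It holds for $i=j$ by Lemma \ref{quiet}. Assume it for $i+1$. Then $\lambda_l^\alpha E(t_{l+1})\le\eta$ for $i\le l<j$, so all times in $[t_i,t_j]$ are $\eta$-quiet.

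Let $t\in[t_i,t_{i+1}]$ be a time on the curve. We have
\[
\int_t^{t_j}\rho^d\cD\,dt'\le A^d\sum_{l=i}^{j-1}\lambda_l^dE(t_{l+1})\le2A^d\eta\lambda_i^2 .
\]
Hence \eqref{back} becomes
\begin{equation}\label{sum}
\frac{\rho(t)^2}2\le\Bigl(C_2\sum_{l=i}^j4^{i-l}\frac{L_l}{L_j}+\frac{c_0^2}4\Bigr)\lambda_i^2 .
\end{equation}
By \eqref{record} and $\lambda(t)\ge\lambda_i/2$, this gives $\rho(t)^2\le8(2C_2+1)\lambda(t)^2<A^2\lambda(t)^2$. So the curve extends to $t_i$.

At $t=t_i$ we have $\rho\ge c_0\lambda_i$, and the sum in \eqref{sum} is therefore at least $4c_1$. The terms with $l>i+n$ contribute at most $c_1$. Consequently,
\begin{equation}\label{long}
L_l\ge c_1L_j\quad\text{for some }l\text{ with }i\le l\le i+n .
\end{equation}
Since $c_1L_j>L'$, Lemma \ref{quiet} yields
\[
\lambda_i^\alpha E(t_i)\le2^{n\alpha}\lambda_l^\alpha E(t_l)\le2^{-\alpha}\eta .
\]
This completes the induction. For $i=i'$, however, \eqref{long} contradicts \eqref{record}.
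\end{proof}

Summing the lengths $L_i\lambda_i^2$, we conclude that $T<\infty$ and
\begin{equation}\label{typeI}
\lambda(t)\asymp\ell(t):=\sqrt{T-t}.
\end{equation}
To obtain lower bounds at every time, we show that concentration costs energy.

\begin{lem}\label{cost}
For every $\theta>0$ there is $c>0$ with the following property. If $t$ is close to $T$ and $|\nabla v(x,t)|\ge\theta\ell(t)^{1-d}$, then
\[
\int_0^t\!\!\int_{B_{\ell(t)}(x)}|\partial_tv|^2\ge c\,\ell(t)^{-\alpha}.
\]
\end{lem}

\begin{proof}
Write $\ell=\ell(t)$. By \eqref{typeI}, there is $L=L(\theta)$ such that $\|\nabla v(t')\|_\infty\le\frac\theta2\ell^{1-d}$ at the time $t'$ with $\ell(t')=L\ell$. The difference $g:=v(t)-v(t')$ satisfies $|\nabla g(x)|\ge\frac\theta2\ell^{1-d}$ and $|D^2g|\le C\ell^{-d}$. By interpolation and the Cauchy--Schwarz inequality,
\[
c\,\ell^{2-\alpha}\le\int_{B_\ell(x)}g^2\le L^2\ell^2\int_{t'}^t\!\int_{B_\ell(x)}|\partial_tv|^2 .\qedhere
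\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
The upper bounds follow from \eqref{typeI} and Proposition \ref{bounds}. Lemma \ref{cost} at the times $t_i$, together with the monotonicity of $E$, gives $E(t)\ge c\,\ell(t)^{-\alpha}$. Thus $-\cL\ge c\,\ell^{-\alpha}$ near $T$. The other lower bounds follow from $-\cL\le M\|v\|_\infty$ and from $-\cL\le C\|u\|_m^m\le CM\|u\|_\infty^{\alpha/d}$, which is a consequence of \eqref{HLS}.
\end{proof}

\section{Proof of Theorem \ref{collapse} and Corollary \ref{cor}}
For a small $\theta>0$, fixed in the next lemma, we call $(x,t)$ \textbf{hot} if $|\nabla v(x,t)|\ge\theta\ell(t)^{1-d}$. We shall trace large values of $\nabla v$ back to hot points. For $t'<t$ and $\varrho>0$, splitting Duhamel's formula at distance $\varrho$ gives
\begin{equation}\label{duhamel}
\begin{split}
|\nabla v(x,t)|\le{}&\sup_{B_\varrho(x)}|\nabla v(t')|+C\sqrt{t-t'}\sup_{B_\varrho(x)\times[t',t]}u\\
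&+Ce^{-\frac{\varrho^2}{8(t-t')}}\|\nabla v(t')\|_\infty+CM(t-t')\varrho^{-d-1}.
\end{split}
\end{equation}

\begin{lem}\label{hot}
There are $\theta,K>0$ with the following properties.
\begin{itemize}
\item[\rm(i)] If $|\nabla v(x,t)|=r^{1-d}$ with $r$ small, there is a hot point $(x',t')$ with $|x-x'|\le Kr$ and $0\le t-t'\le Kr^2$.
\item[\rm(ii)] If $t$ is close to $T$, $\ell(t)/4\le\ell(t')\le\ell(t)/2$ and $(x',t')$ is hot, there is a hot point $(x,t)$ with $|x-x'|\le K\ell(t)$.
\end{itemize}
\end{lem}

\begin{proof}
We prove the two assertions separately.

\step{(i) a large gradient has a hot point nearby}
If $|\nabla v|>(r/2)^{1-d}$ at some point of $B_{2r}(x)\times[t-2r^2,t]$, move to that point and update $r$. Each move at least halves $r$, so the process stops. The total displacement is $O(r)$ in space and $O(r^2)$ in time.

We may thus assume that $|\nabla v|\le(r/2)^{1-d}$ in this cylinder. By Lemma \ref{local}, $u\le Cr^{-d}$ in $B_r(x)\times[t-r^2,t]$. Apply \eqref{duhamel} with $\varrho=r$ and $t'=t-hr^2$, where $0<h<1$. Since $\ell(t')^2\ge hr^2$, estimate \eqref{typeI} bounds the last three terms by
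\[
C\bigl(h^{1/2}+h^{\frac{1-d}2}e^{-\frac1{8h}}+h\bigr)r^{1-d}.
\]
For a fixed small $h$, this is less than $\frac12r^{1-d}$. Hence some $x'\in B_r(x)$ satisfies
\[
|\nabla v(x',t')|\ge\tfrac12r^{1-d}\ge\tfrac12h^{\frac{d-1}2}\ell(t')^{1-d}.
\]
This proves (i) whenever $\theta\le\frac12h^{(d-1)/2}$.

\step{(ii) a hot point has a hot predecessor}
Write $\ell=\ell(t)$. On $[t-\ell^2,t']$ we have $|\nabla v|\le C\ell^{1-d}$ and $|D^2v|+|\partial_tv|\le C\ell^{-d}$. So there is $h=h(\theta)\in(0,1)$ such that $\nabla v$ changes by at most $\frac\theta2\ell^{1-d}$ over a time $h\ell^2$.

Suppose that $|\nabla v(t)|<\theta\ell^{1-d}$ on $B_{K\ell}(x')$. Let $K'=K'(\theta)$ be large and $K>2K'(h^{-1}+1)$. We show by induction on $k\le\lceil1/h\rceil$ that
\[
|\nabla v|\le\tfrac32\theta\ell^{1-d}\quad\text{on }B_{(K-2kK')\ell}(x')\times[t-h\ell^2,\min\{t+kh\ell^2,t'\}].
\]
The case $k=0$ follows from the choice of $h$. If the bound holds for $k$, then $|\nabla v|\le2\theta\ell^{1-d}$ on the same ball for one more time step.

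Apply Lemma \ref{local} with $r=(2\theta)^{-1/(d-1)}\ell$. Here $r\le K'\ell$, and $r^d\le h\ell^2$ when $\ell$ is small. We obtain $u\le C\theta^{d/(d-1)}\ell^{-d}$ from time $t$ on, in a ball whose radius is smaller by $K'\ell$. Now use \eqref{duhamel} with initial time $t$ and $\varrho=K'\ell$. On the ball of radius $(K-2(k+1)K')\ell$ it gives
\[
|\nabla v|\le\bigl(\theta+C\theta^{\frac d{d-1}}+Ce^{-K'^2/8}+CK'^{-d-1}\bigr)\ell^{1-d}\le\tfrac32\theta\ell^{1-d},
\]
provided that $\theta$ is small and then $K'$ is large. This completes the induction. It follows that $|\nabla v(x',t')|\le\frac32\theta\ell^{1-d}<\theta\ell(t')^{1-d}$, so $(x',t')$ is not hot.
\end{proof}

\begin{proof}[Proof of Theorem \ref{collapse}]
The argument has three parts.

\step{(i) finiteness of the blow-up set}
Let $t$ be close to $T$. Since $|D^2v(t)|\le C\ell(t)^{-d}$, the ball of radius $\ell(t)/2$ around a hot point contributes at least $c\,\ell(t)^{-\alpha}$ to $\|\nabla v(t)\|_2^2\le C\ell(t)^{-\alpha}$. Hence the hot points at time $t$ are covered by $n_*$ balls of radius $\ell(t)$, with $n_*$ independent of $t$. By iterating Lemma \ref{hot}(ii), every hot point $(x',t')$ with $\ell(t')\le\ell(t)/2$ has $x'$ in one of the concentric balls of radius $(2K+1)\ell(t)$.

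Let $\mathcal S$ be the set of limit points of sequences $y_n$ for which $|\nabla v(y_n,\tau_n)|\to\infty$ for some $\tau_n<T$. By Lemma \ref{hot}(i), every such sequence eventually lies in the concentric balls of radius $(2K+2)\ell(t)$. It is therefore bounded. Since $\ell(t)$ is arbitrarily small, $1\le\#\mathcal S\le n_*$.

Outside any neighborhood of $\mathcal S$, the gradient $\nabla v$ is bounded up to time $T$. So is $u$, by Lemma \ref{local}. So is $v$, because $\|v(t)-e^{t(\Delta-\gamma)}v_0\|_1\le MT$.

\step{(ii) convergence}
By Lemma \ref{local}, $u$ is uniformly H\"older continuous near time $T$ away from $\mathcal S$. Hence $u(t)$ converges locally uniformly on $\R\setminus\mathcal S$ to some $u_T\in L^1$.

Let $\phi$ be a bounded smooth function that is locally constant on a fixed neighborhood of $\mathcal S$. Then
\[
\Bigl|\frac d{dt}\int\phi u\Bigr|=\Bigl|\int u^m\Delta\phi+u\nabla v\cdot\nabla\phi\Bigr|\le C(\|\Delta\phi\|_\infty+\|\nabla\phi\|_\infty).
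\]
This shows that the family $u(t)$ is tight and that the mass near each $x_i\in\mathcal S$ has a limit. The narrow convergence follows, with some $M_i\ge0$.

\step{(iii) the strict inequality $M_i>M_*$}
Let $r$ be small, and take a cutoff function $\chi$ that equals $1$ on $B_r(x_i)$ and is supported in $B_{2r}(x_i)$. On the annulus between these balls, $u$, $v$ and $\nabla v$ are bounded. Thus \eqref{energy} and Young's inequality give
\[
\cL\bigl(u(t)\one_{B_r(x_i)},\chi v(t)\bigr)+\frac12\int_0^t\!\!\int_{B_r(x_i)}|\partial_tv|^2\le C_r .
\]
By \eqref{HLS} and Theorem \ref{rate}, it follows that
\[
\ell(t)^\alpha\int_0^t\!\!\int_{B_r(x_i)}|\partial_tv|^2\le C\Bigl(\Bigl(\frac1{M_*}\int_{B_r(x_i)}u(t)\Bigr)^{\frac2d}-1\Bigr)_++2C_r\ell(t)^\alpha ,
\]
where $C$ is independent of $r$.

By Lemma \ref{hot}(i), there are hot points converging to $(x_i,T)$. At their times, Lemma \ref{cost} bounds the left-hand side from below by a constant $c>0$ independent of $r$. Letting $t\uparrow T$ along these times and then $r\downarrow0$, we obtain
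\[
c\le C\bigl((M_i/M_*)^{2/d}-1\bigr)_+ .
\]
Therefore $M_i>M_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $M\le M_*$, Theorem \ref{collapse} shows that $u$ is bounded, so a maximal solution is time-global.

Next, consider any bounded time-global solution. By Duhamel's formula, $v$ and $\nabla v$ are bounded. The proof of Proposition \ref{bounds} then shows that $E$ is bounded and that $(u(t),v(t))$ stays in one class $\cK_K$ for almost every large $t$. Hence $\cD\to0$ along a sequence of such times, and Proposition \ref{lower} gives $\cL(u_0,v_0)\ge0$. A maximal solution with negative initial energy is therefore unbounded, and it blows up in finite time by Theorem \ref{rate}.

Finally, let $\sigma:=M/M_*>1$. For $\gamma=0$ we have
\[
\cL(\sigma U,\sigma V)=\frac{\sigma^m-\sigma^2}{m-1}\|U\|_m^m<0 .
\]
Approximating $\sigma U$ in $L^1\cap L^m$ and $\sigma V$ in $\dot H^1$, we obtain smooth compactly supported data with mass $M$ and negative energy. For $\gamma>0$, rescale these data to a small length $\rho$. The term $\gamma v^2/2$ is then of relative size $O(\rho^2)$, so the energy remains negative. The corresponding solution has a collapse mass in $(M_*,M]$. Since $M>M_*$ is arbitrary, the collapse masses accumulate at $M_*$.
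\end{proof}

\end{document}
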